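\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PHP}{\mathrm{PHP}}
\newcommand{\OPHP}{\mathrm{ontoFPHP}}
\newcommand{\PM}{\mathrm{PM}}
\newcommand{\Tr}{\mathcal{T}}

\title{Refuting the Pigeonhole Principle in Depth $d$ Takes Size $2^{\widetilde\Theta(N^{1/d})}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the size of the shortest depth-$d$ Frege refutation of the pigeonhole principle with $N$ holes, up to polylogarithmic factors in the exponent. H\aa stad [FOCS, 2023] proved a lower bound of roughly $2^{N^{1/(4d-2)}}$, and an upper bound of $2^{N^{O(1/d)}}$ has been known since 2001. We show that the answer is $2^{\widetilde\Theta(N^{1/d})}$, by repeatedly embedding a smaller instance along random paths of an expander. The same lower bound follows for perfect matching formulas on spectral expanders with $N$ vertices, and for Tseitin formulas on all connected graphs of treewidth $N$.
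\end{abstract}

\section{Introduction}

How long must the proof of a simple counting fact be, if the proof may only use simple statements? Questions of this kind go back to Cook and Reckhow \cite{CR}, who tied the lengths of propositional proofs to the $\mathsf{NP}$ versus $\mathsf{coNP}$ problem. For Frege systems, the usual textbook calculi, no superpolynomial lower bound is known. Such bounds are known when every line of the proof is a formula of small depth $d$, and one can then ask for the exact trade-off between depth and size.

The central example is the pigeonhole principle. It has a variable $p_{ab}$ for every pigeon $a\in[N+1]$ and hole $b\in[N]$, and the clauses
\[
\PHP_N=\begin{cases}
\ \bigvee_{b}p_{ab} & \text{for every pigeon } a,\\
\ \neg p_{ab}\vee\neg p_{a'b} & \text{for every hole } b \text{ and all } a\ne a'.
\end{cases}
\]
The formula $\OPHP_N$ also contains the clauses $\bigvee_a p_{ab}$ and $\neg p_{ab}\vee\neg p_{ab'}$ for $b\neq b'$. These can only make it easier to refute.

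Haken \cite{Haken} proved an exponential lower bound in depth $1$, and Buss \cite{Buss} gave refutations of polynomial size in unrestricted depth. Ajtai \cite{Ajtai} ruled out polynomial size in every constant depth. His bound was raised to $2^{N^{c^{-d}}}$, for a constant $c>1$, by Pitassi, Beame and Impagliazzo \cite{PBI} and by Kraj\'\i\v{c}ek, Pudl\'ak and Woods \cite{KPW}. Thirty years later H\aa stad \cite{HPHP} obtained roughly $2^{N^{1/(4d-2)}}$ (we quote the form stated in \cite{AARK}). In the other direction, Atserias, Galesi and Gavald\`a \cite{AGG} gave refutations of size $2^{N^{O(1/d)}}$. These results leave the power of $N$ undetermined. We show that it is $1/d$ (see Section \ref{sec:proofs} for the proof system).

\begin{theorem}[Depth--Size Trade-Off For The Pigeonhole Principle]\label{thm:main}
There is an absolute constant $C$ such that the following hold for all sufficiently large $N$ and all $d\ge1$.
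\begin{enumerate}
\item Every depth-$d$ refutation of $\OPHP_N$ has size at least $2^{N^{1/d}/\log^C N}$.
\item $\PHP_N$ has a depth-$d$ refutation of size at most $2^{CdN^{1/d}\log N}$.
\end{enumerate}
\end{theorem}

The lower bound is the main contribution. It holds with the same $d$ in every Frege system, including the one used by H\aa stad (Remark \ref{rem:other}), and it carries over to two other families.

For a graph $G$, let $\PM(G)$ be the CNF which states, by one wide clause and a set of binary clauses at each vertex, that every vertex lies in exactly one chosen edge. A Tseitin formula on $G$ prescribes the parity of the number of chosen edges at each vertex, with an odd sum of prescribed parities.

\begin{corollary}[Perfect Matchings In Spectral Expanders]\label{cor:pm}
There are constants $C,\Delta_0,\varepsilon>0$ such that the following holds for all large odd $N$ and all $d\geq1$. If $G$ is an $(N,\Delta,\lambda)$-graph with $\Delta\ge\Delta_0$ and $\lambda<\varepsilon\Delta$, then depth-$d$ refutations of $\PM(G)$ have size at least $2^{N^{1/d}/\log^CN}$.
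\end{corollary}

\begin{corollary}[Tseitin Formulas On All Graphs]\label{cor:tseitin}
There is a constant $C$ such that, for all large $k$ and all $d\ge1$, depth-$d$ refutations of a Tseitin formula on a connected graph of treewidth $k$ have size at least $2^{k^{1/d}/\log^Ck}$.
\end{corollary}

On cubic expanders, Corollary \ref{cor:tseitin} gives $3$-CNFs in $N$ variables that need size $2^{\widetilde\Omega(N^{1/d})}$. To our knowledge, the best earlier bound of this kind for general $d$ was $2^{\widetilde\Omega(N^{1/(2d)})}$, proved for the grid by H\aa stad and Risse \cite{HR}.

\paragraph{Proof overview.}
We start from the idea by which Biswas and Nenadov \cite{BN}, following Austrin and Risse \cite{AR}, transfer hardness to spectral expanders. They lay a smaller matching instance along paths of the expander, let one variable control each path, and fix the rest of the graph so that all other constraints hold. We use such an embedding $d$ times, as the restriction in a switching argument.

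The embedding has to be random for this purpose. We therefore rewrite the pigeonhole principle as a statement about bounded integer flows on an expander. Since flows can be added, the paths may overlap, and we can route them between independent uniform endpoints. The rest of the graph is fixed by a Gaussian circulation, which also conceals the paths.

Consider a refutation of size $2^t$. To show that its disjunctions become decision trees of depth $t$, we prove that a long branch would allow us to predict the location of $\Omega(t)$ paths before seeing them. This is very unlikely once the embedded instance is smaller than the host by a factor $t\cdot\mathrm{polylog}\,N$. The first round loses only a polylogarithmic factor, and the last instance needs only $t\cdot\mathrm{polylog}\,N$ vertices. Hence we can take $t^d$ close to $N$.

Section \ref{sec:prelims} collects background. Section \ref{sec:flows} relates flows to matchings and to refutations. Section \ref{sec:embed} describes the embedding, and Section \ref{sec:switch} proves the switching lemma. Section \ref{sec:main} proves Theorem \ref{thm:main} and its corollaries. Section \ref{sec:related} discusses related work.

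\section{Preliminaries}\label{sec:prelims}

\subsection{Proof Complexity Preliminaries}\label{sec:proofs}

Formulas are built from literals by $\wedge$ and $\vee$ of arbitrary fan-in, possibly zero. Negation is defined by De Morgan's laws. The \emph{size} of a formula is its number of nodes. Its \emph{depth} is the largest number of maximal blocks of equal connectives on a path from the root, so literals have depth $0$ and clauses have depth $1$. The \emph{disjuncts} of a disjunction are the literals and conjunctions reached from its root through $\vee$-nodes only. They have smaller depth than the disjunction.

\begin{definition}[Depth-$d$ Refutation]
A \emph{line} is a finite set $\Gamma$ of formulas, which we identify with the disjunction of its members. A \emph{refutation} of a CNF $F$ is a sequence of lines ending in the empty line. Each line is a clause of $F$, is an axiom $\{x,\neg x\}$, or follows from earlier lines by weakening, $\vee$-introduction, $\wedge$-introduction or cut:
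\[
\frac{\Gamma}{\Gamma\cup\Gamma'}\qquad
\frac{\Gamma,\psi_j}{\Gamma,\bigvee_i\psi_i}\qquad
\frac{\Gamma,\psi_i\ \text{ for all } i}{\Gamma,\bigwedge_i\psi_i}\qquad
\frac{\Gamma,\psi\qquad\Gamma,\neg\psi}{\Gamma}.
\]
Its \emph{size} is the total size of its lines. It has \emph{depth $d$} if every line has depth at most $d$.
\end{definition}

Thus depth $1$ corresponds to resolution.

\subsection{Graph Theory Preliminaries}

Logarithms are to base $2$. For a vertex set $U$, we write $E(U)$ for the edges with an endpoint in $U$, and $U^{(2)}$ for the vertices at distance at most $2$ from $U$. An \emph{$(m,\Delta,\lambda)$-graph} is a $\Delta$-regular graph on $m$ vertices whose adjacency eigenvalues, apart from the first, have absolute value at most $\lambda$.

By Friedman's theorem \cite{Friedman}, an $(m,16,8)$-graph exists for every sufficiently large $m$. We fix one, call it $X_m$, and choose a vertex $o$ in it, the \emph{source}. By the standard eigenvalue bound on edge expansion, at least $|S|$ edges leave every set $S$ with $|S|\le m/2$.

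\begin{lemma}[Routing Lemma]\label{lem:routing}
Let $\ell\ge\log 2m$ be an integer. For all vertices $u,v$ of $X_m$ there is a distribution on paths from $u$ to $v$ of length at most $\ell$, such that the following holds. If $u$ and $v$ are independent and uniform, then each vertex lies on the path with probability at most $4\ell/m$.
\end{lemma}

\begin{proof}
Take a random walk of $\ell$ steps from $u$, condition it to end in $v$, and erase its loops. The event we condition on has probability at least $1/m-2^{-\ell}\ge1/(2m)$. So for uniform $u$ and $v$, each walk is at most twice as likely as under the stationary random walk. The stationary walk visits a given vertex with probability at most $(\ell+1)/m$.
\end{proof}

\subsection{Probabilistic Tools}

The following tail bound is due to Banaszczyk \cite{Ban}.

\begin{lemma}[Discrete Gaussian Tail]\label{lem:gauss}
Let $r$ be drawn from a lattice $\mathcal L\subseteq\mathbb R^E$ with probability proportional to $\exp(-\|r\|_2^2/2\beta^2)$. Then $\Pr[|r_e|>s]\le2\exp(-s^2/2\beta^2)$ for all $e\in E$ and $s>0$.
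\end{lemma}

\begin{proof}
By Poisson summation, $\sum_{r\in\mathcal L}\exp(-\|r-y\|_2^2/2\beta^2)$ is largest at $y=0$. Completing the square gives $\mathbb E\,e^{\xi r_e}\le e^{\xi^2\beta^2/2}$ for all real $\xi$. Now apply Markov's inequality with $\xi=\pm s/\beta^2$.
\end{proof}

\section{Flows, matchings and evaluations}\label{sec:flows}

Fix a sufficiently large integer $n$, and put
\[
\ell=\lceil\log2n\rceil,\quad B=200\ell^2,\quad L=64B,\quad q=(2B+1)^{16},\quad c_0=2\cdot17^5,\quad\Lambda=q^{2c_0}.
\]
All of these are at most $\log^{O(1)}n$. We use the same values for every graph $X_m$ with $m\le n$.

\subsection{Locally consistent flows}

Orient the edges of $X_m$ arbitrarily. A \emph{flow} is an integer vector $Y$, indexed by the edges, with $\|Y\|_\infty\le B$. We write $Y(u,v)=-Y(v,u)$ for the amount sent from $u$ to $v$, and $\partial Y(v)$ for the net outflow at $v$. A flow is \emph{balanced} at $v$ if $\partial Y(v)=1$ when $v=o$, and $\partial Y(v)=0$ otherwise. No flow is balanced at all vertices.

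\begin{definition}[Consistency]
A flow $Y$ is \emph{$U$-consistent} if, for every set $S$ of at most $m/2$ vertices, some flow agrees with $Y$ on $E(U)$ and is balanced at all vertices of $S$.
\end{definition}

This property depends only on the values of $Y$ on $E(U)$. It passes to subsets of $U$, and it implies that $Y$ is balanced on $U$.

\begin{lemma}[Extension Lemma]\label{lem:extend}
\leavevmode
\begin{enumerate}
\item[(a)] If $Y$ is not $U$-consistent, there is a set $S$ with $|S|\le32|U|$ such that no flow agreeing with $Y$ on $E(U)$ is balanced on $S$. In particular, every flow is $\emptyset$-consistent.
\item[(b)] If $Y$ is $U$-consistent, $U\subseteq U'$ and $|U'|\le m/(64q)$, then some $U'$-consistent flow agrees with $Y$ on $E(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $S_0$ be a set of at most $m/2$ vertices for which the definition fails. Among the flows agreeing with $Y$ on $E(U)$, let $Y'$ minimise the total absolute imbalance on $S_0$. Suppose the outflow at some $u\in S_0$ is too small. The other case is the same with directions reversed.

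Let $S$ be the set of vertices reachable from $u$ along edges outside $E(U)$ that carry less than $B$ in the direction of travel. Then $S\subseteq S_0$, and no vertex of $S$ has too large an outflow. Otherwise, pushing one unit from $u$ along such a path would reduce the imbalance.

The net outflow of $S$ is therefore less than balance requires, and in particular at most $0$. Every edge that leaves $S$ and is not in $E(U)$ carries $B$ units outwards. So no flow agreeing with $Y$ on $E(U)$ has a larger outflow from $S$, and none is balanced on $S$. As the net outflow is at most $0$, at least half of the edges leaving $S$ lie in $E(U)$. By expansion, $|S|\le2|E(U)|\le32|U|$.

(b) It suffices to treat $U'=U\cup\{v\}$. There are at most $q$ ways to assign the edges in $E(U')\setminus E(U)$. If none is $U'$-consistent, let $S$ be the union of the sets that (a) gives for them. Then $|S|\le32q|U'|\le m/2$, and no flow agreeing with $Y$ on $E(U)$ is balanced on $S$. This is a contradiction.
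\end{proof}

\subsection{From flows to matchings}\label{sec:clouds}

Replace each vertex of $X_m$ by a \emph{cloud} of $L$ \emph{slots}, each holding one pigeon and one hole. The cloud of $o$ gets one more slot $\star$, which holds a pigeon but no hole. We identify clouds with vertices.

An \emph{arc} is a pair $(a,b)$ of slots, with $b\ne\star$, whose clouds are equal or adjacent. It says that the pigeon of $a$ sits in the hole of $b$. Loops $(a,a)$ are allowed. An arc \emph{meets} its slots and their clouds. A \emph{matching} is a set of arcs with distinct tails and distinct heads. A cloud is \emph{full} in a matching if all its pigeons and holes are used.

For a matching $\mu$, let $Y_\mu(u,v)$ be the number of arcs from $u$ to $v$ minus the number from $v$ to $u$. We call $\mu$ \emph{light} if $Y_\mu$ is a flow and at most $2B$ arcs join any two distinct clouds. If $Y_\mu$ is balanced at $v$, then $v$ has equally many free pigeons and free holes, so it can be made full by adding arcs inside $v$.

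Each flow $Y$ has a \emph{standard matching} $\mu(Y)$. In every cloud, reserve a separate list of $B$ slots for each of its $16$ neighbours. If $Y(u,v)=y>0$, join the first $y$ slots that $u$ reserves for $v$, in order, to the first $y$ slots that $v$ reserves for $u$. Then, inside each cloud, match free pigeons to free holes in a fixed order until one kind runs out. The construction has three properties:
\begin{itemize}
\item $\mu(Y)$ is light and $Y_{\mu(Y)}=Y$;
\item the arcs of $\mu(Y)$ that meet $v$ depend only on the values of $Y$ on $E(\{v\})$;
\item if $Y$ is balanced at $v$, then $v$ is full in $\mu(Y)$.
\end{itemize}

The spare slots let us prescribe a few arcs without changing the flow.

\begin{lemma}[Completion Lemma]\label{lem:complete}
Let $Y$ be a flow, $R$ a set of clouds, and $\mu$ a light matching with $Y_\mu=Y$ on $E(R)$. Let $\rho$ be the set of arcs of $\mu$ that meet $R$. Let $\sigma$ be a set of arcs not meeting $R$, such that $\rho\cup\sigma$ is a matching and every cloud meets at most $4$ arcs of $\sigma$. Then there is a light matching $\mu'\supseteq\sigma$ with $Y_{\mu'}=Y$ whose arcs meeting $R$ are exactly $\rho$, and in which every cloud outside $R$ where $Y$ is balanced is full.
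\end{lemma}

\begin{proof}
Start from $\rho\cup\sigma$. For each edge $uv\notin E(R)$, add at most $B+4$ arcs between $u$ and $v$ to make their net number equal to $Y(u,v)$. At most $B+8\le2B$ arcs then join $u$ and $v$. Throughout, a cloud outside $R$ meets at most $32B+4<L$ arcs, so a free pigeon and a free hole are always available. Finally, fill the balanced clouds outside $R$ with internal arcs.
\end{proof}

\subsection{Evaluations}

A \emph{tree} over $X_m$ is a decision tree with outputs in $\{0,1\}$ that asks for vertices. The answer to $v$ is the flow on $E(\{v\})$, so there are at most $q$ answers. Every flow follows exactly one branch, and we keep only branches that some flow follows. The next definition adapts the evaluations of \cite{KPW,UF}.

\begin{definition}[Evaluation]
Let $F$ be a CNF. Let $\Phi$ be a set of formulas closed under negation and under taking disjuncts. A \emph{$t$-evaluation} of $\Phi$ over $X_m$ gives each $\varphi\in\Phi$ a tree $\Tr_\varphi$ of depth at most $t$. With $Q_\varphi(Y)$ the set of vertices that $\Tr_\varphi$ asks on $Y$, we require the following.
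\begin{enumerate}
\item[(E1)] $\Tr_{\neg\varphi}$ is $\Tr_\varphi$ with its outputs flipped.
\item[(E2)] If $\varphi$ is a disjunction, then for each $1$-branch of $\Tr_\varphi$ there is a disjunct $\psi$ with $\Tr_\psi(Y)=1$ for all $Y$ following that branch.
\item[(E3)] If $\psi$ is a disjunct of $\varphi$, $\Tr_\psi(Y)=1$ and $Y$ is $(Q_\varphi(Y)\cup Q_\psi(Y))$-consistent, then $\Tr_\varphi(Y)=1$.
\item[(E4)] If $\varphi$ is a clause of $F$ and $Y$ is $Q_\varphi(Y)$-consistent, then $\Tr_\varphi(Y)=1$.
\end{enumerate}
\end{definition}

\begin{lemma}[Soundness Lemma]\label{lem:sound}
Let $m\ge t\Lambda$, and let $\Phi$ consist of the lines of a refutation of $F$, their subformulas, and the negations of all these. Then $\Phi$ has no $t$-evaluation over $X_m$.
\end{lemma}

\begin{proof}
Suppose it has one. A \emph{condition} is a pair $(U,Y)$ in which $Y$ is $U$-consistent. An \emph{extension} enlarges $U$ and keeps the values on the old set $E(U)$. A condition \emph{forces} $\varphi$ if $Q_\varphi(Y)\subseteq U$ and $\Tr_\varphi(Y)=1$. It \emph{decides} $\varphi$ if it forces $\varphi$ or $\neg\varphi$. Forcing is preserved by extensions.

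All conditions below have $|U|\le10t$, so Lemma \ref{lem:extend}(b) applies to them. By following $\Tr_\varphi$, we can thus decide any $\varphi$ by adding at most $t$ vertices. For $\varphi=\bigvee_j\psi_j$ we have two further facts.
\begin{enumerate}
\item[(F1)] \emph{If a condition forces $\varphi$, then an extension by at most $2t$ vertices forces some $\psi_j$.} By (E2) we can force a disjunct of $\varphi$. It is either some $\psi_j$ or a disjunct of some $\psi_j$. In the second case decide $\psi_j$ and use (E3).
\item[(F2)] \emph{No condition forces both $\psi_j$ and $\neg\varphi$.} Either $\psi_j$ is a disjunct of $\varphi$, or by (E2) an extension forces a disjunct of $\psi_j$, which is a disjunct of $\varphi$. Both cases contradict (E3).
\end{enumerate}

We claim that no condition forces the negation of a line. Otherwise take the first such line $\Gamma$, and shrink the condition to at most $t$ vertices. By (F2), no extension forces a member of $\Gamma$. On the other hand, an extension that decides a premise of $\Gamma$ must force it. By (F1) we can then force a member of that premise, which must lie outside $\Gamma$. Each way of obtaining $\Gamma$ now gives a contradiction.
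\begin{itemize}
\item A clause of $F$ is excluded by (E4), and an axiom $\{x,\neg x\}$ by deciding $x$.
\item The premise of a weakening has no member outside $\Gamma$.
\item For $\vee$-introduction, the premise lets us force $\psi_j$. Deciding $\bigvee_i\psi_i\in\Gamma$ then forces it, by (F2).
\item For $\wedge$-introduction, deciding $\bigwedge_i\psi_i\in\Gamma$ forces its negation. By (F1) we can force some $\neg\psi_j$, and the $j$th premise then lets us force $\psi_j$.
\item For a cut, decide $\psi$ and use the premise whose cut formula has been forced false.
\end{itemize}
This proves the claim. But by (E2) the tree of the empty line has no $1$-branch. Deciding that line, starting from $U=\emptyset$, forces its negation.
\end{proof}

\begin{remark}\label{rem:other}
For large $n$, the lemma also holds for any Frege system given by finitely many sound rule schemes over $\wedge,\vee,\neg$, with formulas read in negation normal form. Given an application of a rule, decide the $O(1)$ formulas that instantiate subformulas of the scheme. By (E1), (F1) and (F2), the forced values obey the truth tables. So the premises cannot be forced together with the negation of the conclusion. Our lower bounds use the rules only through Lemma \ref{lem:sound}.
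\end{remark}

\section{Random embedding}\label{sec:embed}

In this section and the next, $w$, $t$ and $m\le n$ are integers with
\begin{equation}\label{eq:range}
\ell^2\le w\le t\qquad\text{and}\qquad m':=\lfloor m/(w\Lambda)\rfloor\ge t\Lambda.
\end{equation}
The \emph{host} is $X_m$, with source $o$. The \emph{guest} is $X_{m'}$, with source $o'$. Clouds, slots, arcs and matchings always refer to the guest.

\begin{definition}[Random Embedding]
Place $\star$ at $o$, and place every other slot at an independent uniform vertex of the host. Given the positions, independently draw a path $P_g$ for each arc $g=(a,b)$ with $a\ne b$, from the position of $a$ to that of $b$, as in Lemma \ref{lem:routing}. A loop gets the one-vertex path at its position. The positions and paths form the \emph{embedding}.

Let $\mathcal L$ be the lattice of integer circulations of the host, that is, of integer vectors $r$ with $\partial r=0$. Independently of the embedding, draw a \emph{mask} $r\in\mathcal L$ with probability $\nu(r)$ proportional to $\exp(-\|r\|_2^2/(16B\ell))$. Regarding each path as a unit flow, define
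\[
x(\mu)=r+\sum_{g\in\mu}P_g
\]
for a matching $\mu$, and $x(Y)=x(\mu(Y))$ for a flow $Y$ on the guest.
\end{definition}

An arc \emph{touches} a set $U$ of host vertices if its path contains a vertex of $U$. Let $K(U)$ be the set of clouds met by arcs that touch $U$. The values of $x(\mu)$ on $E(U)$ depend only on which of these arcs lie in $\mu$. In particular, $Y$ on $E(K(U))$ determines $x(Y)$ on $E(U)$.

An arc that does not meet $\star$ touches a given vertex with probability at most $\kappa=4\ell/m$. Arcs with no common slot have independent paths. The number $A$ of arcs is at most $20m'L^2$, so $Aw\kappa\le80\ell L^2/\Lambda$. For large $n$ this gives
\begin{equation}\label{eq:small}
6(18L)^4\,Aw\kappa\le q/\Lambda\le(16q)^{-c_0}.
\end{equation}

\begin{lemma}[Good Embeddings]\label{lem:good}
Let $\mathcal U$ be a family of at most $2^{t+1}q^t$ sets, each of at most $w$ host vertices. With probability at least $1/2$ all of the following hold.
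\begin{enumerate}
\item[(G1)] $\|r\|_\infty\le B/2$.
\item[(G2)] Each host vertex is touched by at most $6\ell$ arcs of any one matching.
\item[(G3)] $|K(U)|\le t$ for every $U\in\mathcal U$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:gauss} with $\beta^2=8B\ell$, (G1) fails with probability at most $16n\,e^{-B/(64\ell)}\le16n\,e^{-3\ell}=o(1)$.

An arc of a matching shares a slot with at most two other arcs of it. So if (G2) fails at a vertex, that vertex is touched by $2\ell$ arcs which avoid $\star$ and have no common slots. By \eqref{eq:small}, this happens somewhere with probability at most $n(A\kappa)^{2\ell}=o(1)$.

For $U\in\mathcal U$, take a maximal family of arcs that touch $U$, avoid the cloud $o'$, and meet pairwise disjoint sets of clouds. If it has $j$ members, then every arc touching $U$ meets one of at most $2j+1$ clouds, so $|K(U)|\le17(2j+1)$. Hence $|K(U)|>t$ implies $j\ge t/50$. This has probability at most $(Aw\kappa)^{t/50}\le(16q)^{-t}$. So (G3) fails with probability at most $2\cdot8^{-t}$.
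\end{proof}

\begin{lemma}[Embedding Preserves Consistency]\label{lem:transfer}
Assume (G1) and (G2). Then $x(Y)$ is a flow for every flow $Y$ on the guest. If $|U|\le2t$ and $Y$ is $K(U)$-consistent, then $x(Y)$ is $U$-consistent.
\end{lemma}

\begin{proof}
The first assertion holds because $B/2+6\ell\le B$. If the second fails, Lemma \ref{lem:extend}(a) gives a set $S$ of at most $64t$ host vertices on which no flow agreeing with $x(Y)$ on $E(U)$ is balanced. Let $S'$ be the set of clouds with a slot placed in $S$. Applying (G2) to the matching of all loops gives $|S'|\le6\ell|S|+1\le m'/2$.

So some flow $Y'$ agrees with $Y$ on $E(K(U))$ and is balanced on $S'$. The clouds of $S'$ are full in $\mu(Y')$. Every slot placed in $S$ therefore starts one path of $\mu(Y')$ and ends one, except that $\star$ only starts one. Thus $x(Y')$ is balanced on $S$ and agrees with $x(Y)$ on $E(U)$, a contradiction.
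\end{proof}

\section{The switching lemma}\label{sec:switch}

A \emph{term} $T$ consists of a set $U_T$ of at most $w$ host vertices and an assignment of values to $E(U_T)$. A matching $\mu$ \emph{satisfies} $T$ if $x(\mu)$ takes these values. An arc touches $T$ if it touches $U_T$. Fix an ordered list of terms, independently of the embedding and the mask. We build a tree over the guest for their disjunction.

Suppose a set $D$ of clouds has been asked, with answers $\tau$. These answers determine the arcs of the standard matching that meet $D$. An arc is \emph{fresh} if it does not meet $D$. Let $K_D(T)$ be the set of clouds met by fresh arcs that touch $T$.

\begin{definition}[Open Terms]
Let $W$ be a set of clouds disjoint from $D$. A matching $\mu$ is \emph{$(\tau,W)$-admissible} if
\begin{itemize}
\item $\mu$ is light, and its arcs meeting $D$ are exactly those determined by $\tau$;
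\item $Y_\mu$ is $(D\cup W)$-consistent;
\item every cloud of $W$ is full in $\mu$.
\end{itemize}
A term $T$ is \emph{open} if some $(\tau,K_D(T))$-admissible matching satisfies it.
\end{definition}

Admissibility passes to subsets of $W$. Note that $\mu$ need not be a standard matching.

The \emph{canonical tree} first asks $o'$, and then proceeds in stages. If no term is open, it outputs $0$. Otherwise let $T$ be the first open term. If $K_D(T)=\emptyset$, it outputs $1$. If not, it asks the clouds of $K_D(T)^{(2)}\setminus D$ in a fixed order and starts the next stage.

\begin{lemma}[Correctness Of The Canonical Tree]\label{lem:correct}
\leavevmode
\begin{enumerate}
\item[(a)] For each $1$-branch there is a term satisfied by $\mu(Y)$ for all $Y$ following that branch.
\item[(b)] Suppose the tree asks the set $D$ on $Y$, that $\mu(Y)$ satisfies a term $T$, and that $Y$ is $(D\cup K(U_T))$-consistent. Then the tree outputs $1$ on $Y$.
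\end{enumerate}
\end{lemma}

\begin{proof}
At a $1$-leaf, every arc touching the first open term meets $D$. On such arcs $\mu(Y)$ agrees with the admissible matching that satisfies the term. This proves (a). In (b), the matching $\mu(Y)$ itself shows that $T$ is open at the leaf.
\end{proof}

\begin{lemma}[Switching Lemma]\label{lem:switch}
Call an outcome \emph{bad} if (G1) and (G2) hold, $|K(U_T)|\le t$ for every term $T$, and the canonical tree has depth greater than $t$. A bad outcome has probability at most $8^{-t}$.
\end{lemma}

\begin{proof}
We assign a short certificate to each bad outcome, and show that the certificate predicts the location of many paths.

\paragraph{Step 1: the certificate.}
Fix a bad outcome and a branch of length greater than $t$. At the start of stage $i$ on this branch, let $D_i$ be the set asked, $\tau_i$ the answers, and $T_i$ the first open term. Put $K_i=K_{D_i}(T_i)$, and let $\mu_i$ be a $(\tau_i,K_i)$-admissible matching that satisfies $T_i$. We have $D_{i+1}=D_i\cup K_i^{(2)}$. Let $h$ be the stage with $|D_h|\le t<|D_{h+1}|$. Since $|K_h|\le t$, we have $|D_{h+1}|\le300t$.

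Distances between arcs are measured in the guest, between the clouds they meet. For $i\le h$, let $M_i$ be a maximal set of arcs that are fresh at stage $i$, touch $T_i$, and are at pairwise distance at least $3$. Every cloud of $K_i^{(2)}$ is within distance $5$ of an arc of $M_i$, so $|D_{i+1}\setminus D_i|\le c_0|M_i|$. Therefore
\[
j:=|M_1|+\dots+|M_h|\ge t/c_0 .
\]
An arc that is fresh after stage $i$ avoids $K_i^{(2)}$. Hence
\begin{equation}\label{eq:far}
\text{for } i<i',\text{ every arc of }M_{i'}\text{ is at distance at least $3$ from }K_i .
\end{equation}
In particular, the $j$ chosen arcs are at pairwise distance at least $3$. None of them meets $o'$.

For $f\in M_i$, let $\sigma_f$ be the set of arcs of $\mu_i$ that share a slot with $f$. The clouds of $f$ are full in $\mu_i$. So each slot of $f$ is the tail of exactly one arc of $\sigma_f$ and the head of exactly one, and $|\sigma_f|\le4$. Different sets $\sigma_f$ meet disjoint sets of clouds. Let $\sigma_{\ge i}$ be the union of the $\sigma_f$ over $f\in M_i\cup\dots\cup M_h$, and put $\sigma=\sigma_{\ge1}$.

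The \emph{certificate} consists of $M_1,\dots,M_h$, the sets $\sigma_f$, and the sequence of answers in $\tau_h$, padded to length $t$. It does not name the clouds to which the answers belong. The number of certificates with a given $j$ is at most
\begin{equation}\label{eq:count}
q^t\bigl(2A(18L)^4\bigr)^j .
\end{equation}
From now on we consider only certificates that arise from some bad outcome.

\paragraph{Step 2: shifting the mask.}
For each slot of each chosen arc $f$, pick a \emph{twin} in the same cloud that is not met by $\sigma_f$. Distinct slots get distinct twins, by a rule that depends only on the certificate. For $g\in\sigma$, let $g'$ be obtained from $g$ by replacing the slots of chosen arcs by their twins. The arcs $g'$ form a matching, and they share no slot with any chosen arc. Put
\[
z=\sum_{g\in\sigma}(P_g-P_{g'}),\qquad r^*=r+z .
\]
Each replaced slot occurs once as a tail and once as a head in $\sigma$, so $z\in\mathcal L$. We have $\|z\|_1\le8j\ell$, and $\|z\|_\infty\le12\ell\le B$ by (G2). With (G1) this gives
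\[
\|r^*\|_2^2-\|r\|_2^2=2\langle r,z\rangle+\|z\|_2^2\le2B\|z\|_1\le16B\ell j,
\]
and hence
\begin{equation}\label{eq:shift}
\nu(r)\le e^j\,\nu(r^*).
\end{equation}

\paragraph{Step 3: recovering the terms.}
Let $H_i$ be the set of slots of the arcs in $M_i\cup\dots\cup M_h$, with $H_{h+1}=\emptyset$. An arc is \emph{visible at stage $i$} if it does not meet $H_i$. The \emph{view} at stage $i$ consists of the positions of the slots outside $H_i$ and the paths of the visible arcs.

If a matching $\mu$ contains $\sigma_{\ge i}$, then none of its other arcs meets $H_i$. For such $\mu$ we have
\begin{equation}\label{eq:view}
x(\mu)=r^*+\sum_{g\in\mu\setminus\sigma_{\ge i}}P_g-\sum_{g\in\sigma\setminus\sigma_{\ge i}}P_g+\sum_{g\in\sigma}P_{g'},
\end{equation}
and all arcs on the right are visible at stage $i$.

Let $Z_i$ be the set of clouds outside $D_i$ that are equal or adjacent to a cloud containing a slot of $H_i$. Let $V_i(T)$ be the set of clouds met by arcs that touch $T$ and are both fresh and visible at stage $i$. Say that $T$ \emph{passes} at stage $i$ if it is satisfied by some $(\tau_i,Z_i\cup V_i(T))$-admissible matching containing $\sigma_{\ge i}$. By \eqref{eq:view}, this can be checked from the certificate, $r^*$, $D_i$, $\tau_i$ and the view.

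We claim that \emph{$T_i$ is the first term that passes at stage $i$.} A fresh arc that is not visible meets only clouds of $Z_i$. So $K_{D_i}(T)\subseteq Z_i\cup V_i(T)$, and every term that passes is open. It remains to show that $T_i$ passes.

Put $R=D_i\cup K_i$. Since $R\cup Z_i\subseteq D_{h+1}$ and $300t\le m'/(64q)$, Lemma \ref{lem:extend}(b) gives an $(R\cup Z_i)$-consistent flow $Y'$ that agrees with $Y_{\mu_i}$ on $E(R)$. Let $\rho$ be the set of arcs of $\mu_i$ that meet $R$. It contains $\sigma_f$ for every $f\in M_i$. Now let $f\in M_{i'}$ with $i'>i$.
\begin{itemize}
\item The matchings $\mu_i$ and $\mu_{i'}$ have the same arcs meeting $D_i$. So the arcs of $\rho$ that meet $D_i$ form a matching together with $\sigma_f$, and the arcs of $\sigma_f$ that meet $D_i$ lie in $\rho$.
\item By \eqref{eq:far}, no arc meeting $K_i$ shares a cloud with an arc of $\sigma_f$.
\end{itemize}
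Thus $\rho\cup\sigma_{\ge i}$ is a matching, and the arcs of $\sigma_{\ge i}\setminus\rho$ avoid $R$. Apply Lemma \ref{lem:complete} to $Y'$, $R$, $\mu_i$ and $\sigma_{\ge i}\setminus\rho$. The resulting matching $\mu'$ contains $\sigma_{\ge i}$ and is $(\tau_i,Z_i\cup K_i)$-admissible. Every arc touching $T_i$ meets $R$, and on those arcs $\mu'$ agrees with $\mu_i$. So $\mu'$ satisfies $T_i$. As $V_i(T_i)\subseteq K_i$, the claim follows.

\paragraph{Step 4: the probability of a certificate.}
Fix a certificate. We define a decoder whose input is an arbitrary $r^*\in\mathcal L$ and an arbitrary embedding. It starts from $D_1=\{o'\}$ and the first recorded answer. At stage $i=1,\dots,h$ it does the following.
\begin{enumerate}
\item It finds the first term $\widehat T_i$ that passes, taking \eqref{eq:view} as the definition of $x(\mu)$.
\item It checks that every arc of $M_i$ touches $\widehat T_i$.
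\item It forms the set $\widehat K_i$ of clouds met by the fresh arcs that touch $\widehat T_i$ and are visible at stage $i+1$. It puts $D_{i+1}=D_i\cup\widehat K_i^{(2)}$ and, if $i<h$, reads the answers for the new clouds from the certificate.
\end{enumerate}
The decoder \emph{succeeds} if all these steps can be carried out and all checks hold.

For a bad outcome with this certificate, the decoder succeeds on $r^*=r+z$. Indeed, by induction it holds the correct $D_i$ and $\tau_i$. Then $\widehat T_i=T_i$ by the claim. By \eqref{eq:far}, no fresh arc touching $T_i$ meets $H_{i+1}$, so $\widehat K_i=K_i$.

Now fix $r^*$ and let the embedding be random. The view at stage $i$ determines whether the earlier stages succeeded, and it determines $\widehat T_i$. Conditionally on this view, the slots of the arcs in $M_i$ still have independent uniform positions. So these arcs touch $\widehat T_i$ independently, each with probability at most $w\kappa$. The decoder therefore succeeds with probability at most $(w\kappa)^j$.

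For a fixed certificate and embedding, the map $r\mapsto r+z$ is injective. By \eqref{eq:shift}, the bad outcomes with this certificate have total probability at most $(ew\kappa)^j$. Summing with \eqref{eq:count} and \eqref{eq:small}, the probability of a bad outcome is at most
\[
q^t\sum_{j\ge t/c_0}\bigl(2e(18L)^4Aw\kappa\bigr)^j\le q^t\cdot2(16q)^{-t}\le8^{-t}.\qedhere
\]
\end{proof}

\begin{corollary}[One Round]\label{cor:round}
Assume \eqref{eq:range}. Let $\Phi$ have a $w$-evaluation over $X_m$, with $|\Phi|\le2^{t+1}$. Let $\Psi$ be a set of at most $2^t$ disjunctions outside $\Phi$, none a clause of $F$, whose disjuncts lie in $\Phi$. Then $\Phi\cup\Psi\cup\{\neg\varphi:\varphi\in\Psi\}$ has a $t$-evaluation over $X_{m'}$.
\end{corollary}

\begin{proof}
Each branch of a given tree is a term. Let $\mathcal U$ be the family of vertex sets of these terms. For $\varphi\in\Psi$, list the $1$-branches of the trees of its disjuncts. By Lemmas \ref{lem:good} and \ref{lem:switch}, with probability at least $1/2-4^{-t}>0$, the events (G1)--(G3) hold and the canonical trees of all these lists have depth at most $t$. Fix such an outcome.

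For $\varphi\in\Phi$, the new tree runs the old tree on $x(Y)$. To answer a question $u$, it asks the clouds of $K(\{u\})$ that it has not yet asked. On $Y$ it thus asks exactly $K(Q_\varphi(x(Y)))$, so its depth is at most $t$ by (G3). Properties (E1) and (E2) are inherited directly. Properties (E3) and (E4) are inherited by Lemma \ref{lem:transfer}.

For $\varphi\in\Psi$ use its canonical tree, and flip the outputs for $\neg\varphi$. The two parts of Lemma \ref{lem:correct} are (E2) and (E3).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{The lower bound}

Call a CNF $F$ \emph{local over $X_n$} if there is a map from flows on $X_n$ to assignments of $F$ with the following property. Each clause $\gamma$ has a set $S_\gamma$ of at most $\ell^2$ vertices such that the flow on $E(S_\gamma)$ determines all variables of $\gamma$, and $\gamma$ is satisfied whenever the flow is balanced on $S_\gamma$.

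\begin{theorem}[Hardness Of Local Formulas]\label{thm:local}
There is an absolute constant $C$ such that, for all large $n$ and all $d\ge1$, every depth-$d$ refutation of a CNF that is local over $X_n$ has size at least $2^{n^{1/d}/\log^Cn}$.
\end{theorem}

\begin{proof}
Put $t=\lfloor n^{1/d}/(2\Lambda\ell)^2\rfloor$. If $t<\ell^2$, then for a suitable $C$ the claimed bound is at most $2$, and there is nothing to prove. Otherwise suppose a depth-$d$ refutation has size at most $2^t$. Let $\Phi$ be as in Lemma \ref{lem:sound}. It has at most $2^{t+1}$ members, of which at most $2^t$ are disjunctions. We construct an evaluation of $\Phi$ in three steps.
\begin{enumerate}
\item Let $\Phi_0$ consist of the literals in $\Phi$, the clauses of $F$ in $\Phi$, and their negations. Set variables that do not occur in $F$ to $0$. Each formula of $\Phi_0$ is computed exactly by a tree that asks a suitable set $S_\gamma$, or asks nothing. By locality, these trees form an $\ell^2$-evaluation over $X_n$.
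\item Put $n_1=\lfloor n/(\ell^2\Lambda)\rfloor$ and $n_{i+1}=\lfloor n_i/(t\Lambda)\rfloor$. Our choice of $t$ gives $n\ge\ell^2t^d(2\Lambda)^{d+1}$. Hence $n_i\ge t\Lambda$ for all $i\le d$.
\item Let $\Phi_i$ consist of $\Phi_0$ and the formulas of $\Phi$ of depth at most $i$. Apply Corollary \ref{cor:round} once with $w=\ell^2$, and then $d-1$ times with $w=t$. After $i$ applications we have a $t$-evaluation of $\Phi_i$ over $X_{n_i}$.
\end{enumerate}
Since $\Phi_d=\Phi$, this contradicts Lemma \ref{lem:sound}. So the size exceeds $2^t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Choose $n=\Theta(N/\log^2N)$ with $nL\le N$. Identify $nL+1$ pigeons and $nL$ holes with those in the clouds of $X_n$, and match the others by a fixed bijection. For a flow $Y$, set $p_{ab}=1$ exactly for the pairs in this bijection or in $\mu(Y)$.

Each clause $\gamma$ of $\OPHP_N$ concerns a single pigeon or a single hole. Take $S_\gamma=\{v\}$ if it lies in the cloud $v$, and $S_\gamma=\emptyset$ if it lies in no cloud. By the three properties of the standard matching, $\OPHP_N$ is local over $X_n$. Now apply Theorem \ref{thm:local}.
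\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
For $d=1$, search for the hole of each pigeon in turn until two pigeons collide. This gives a tree-like resolution refutation of size $N^{O(N)}$.

Let $d\ge2$ and $r=\lceil N^{1/d}\rceil$. Put the holes at the leaves of a tree in which every leaf has depth $d$ and every node has at most $r$ children. Write $|u|$ for the number of holes below a node $u$. For $0\le i\le N+1$ and each node $u$ of height between $1$ and $d-1$, we define a family of conjunctions, the \emph{cases} of $(i,u)$. Each case has a \emph{value} in $\{0,\dots,|u|\}$, meant to count the holes below $u$ that are occupied by the first $i$ pigeons. Let $\Gamma_{i,u}(k)$ be the line consisting of all cases with a value other than $k$.

\begin{itemize}
\item If $u$ has height $1$, consider the decision tree which, for each hole $b$ below $u$, reads $p_{1b},\dots,p_{ib}$ until it finds a $1$. Each branch gives a case, the conjunction of its literals. Its value is the number of ones found.
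\item If $u$ has larger height, let $\mathbf k=(k_v)$ be a tuple with $0\le k_v\le|v|$ for each child $v$. Put $\Gamma_i(\mathbf k)=\bigcup_v\Gamma_{i,v}(k_v)$ and $|\mathbf k|=\sum_vk_v$. The tuple gives the case $\theta_{\mathbf k}=\bigwedge_{\theta\in\Gamma_i(\mathbf k)}\neg\theta$, of value $|\mathbf k|$.
\end{itemize}
We also use the notation $\Gamma_i(\mathbf k)$ at the root. A case at height $h$ has depth at most $h$, so all lines below have depth at most $d$. Each pair $(i,u)$ has at most $s=(N+2)^r$ cases, each of size $s^{O(d)}$. The lines $\{\theta,\neg\theta\}$ have the usual derivations of polynomial size. From them, $\wedge$-introduction gives
\begin{equation}\label{eq:defline}
\{\theta_{\mathbf k}\}\cup\Gamma_i(\mathbf k).
\end{equation}

\emph{Branching.} For each $(i,u)$ we derive \emph{totality}, the line of all its cases, and \emph{exclusivity}, the lines $\{\neg\theta,\neg\theta'\}$ for cases of different values. These allow us to \emph{branch} on $(i,u)$, that is, to derive a line $\Gamma$ from the lines $\Gamma\cup\Gamma_{i,u}(k)$ for all $k$. Indeed, cuts with exclusivity give $\Gamma\cup\{\neg\theta\}$ for every case $\theta$, and cuts with totality then give $\Gamma$.

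At height $1$, totality follows by cuts along the decision tree. Exclusivity holds because distinct cases contain complementary literals. At larger heights, totality follows from \eqref{eq:defline} by branching on all children. If $k_v\ne k'_v$, then every case of $(i,v)$ is an immediate subformula of $\neg\theta_{\mathbf k}$ or of $\neg\theta_{\mathbf k'}$. So exclusivity follows from the totality of $(i,v)$ by $\vee$-introductions.

\emph{Adding a pigeon.} By induction on the height of $u$, we derive
\begin{align}
&\Gamma_{i,u}(k)\cup\Gamma_{i+1,u}(k') &&\text{for } k'<k,\label{eq:mono}\\
&\{\neg p_{i+1,b}\}\cup\Gamma_{i,u}(k)\cup\Gamma_{i+1,u}(k) &&\text{for every hole $b$ below } u.\label{eq:strict}
\end{align}
At height $1$, use cuts along the decision tree of $(i+1,u)$ and, for \eqref{eq:strict}, on $p_{i+1,b}$. The literals on each branch either make a member of the required line true or place two pigeons in $b$.

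At larger heights, branch on all children at times $i$ and $i+1$, with tuples $\mathbf k$ and $\mathbf k'$. If one of these does not have the sum named in the required line, weaken \eqref{eq:defline}. Otherwise $|\mathbf k'|\le|\mathbf k|$. If some child has $k'_v<k_v$, weaken \eqref{eq:mono} for that child. If not, then $\mathbf k'=\mathbf k$, which can happen only for \eqref{eq:strict}, and we weaken \eqref{eq:strict} for the child above $b$. At the root, the last two alternatives give
\begin{equation}\label{eq:root}
\{\neg p_{i+1,b}\}\cup\Gamma_i(\mathbf k)\cup\Gamma_{i+1}(\mathbf k')\qquad\text{for every hole $b$, whenever }|\mathbf k'|\le|\mathbf k|.
\end{equation}

\emph{The contradiction.} At the root we derive $\Gamma_i(\mathbf k)$ for all tuples with $|\mathbf k|<i$, by induction on $i$. There are none for $i=0$. To derive $\Gamma_{i+1}(\mathbf k')$ with $|\mathbf k'|\le i$, branch on the children at time $i$. A tuple with $|\mathbf k|<i$ is covered by induction. For any other tuple, cut the lines \eqref{eq:root} against the clause $\bigvee_bp_{i+1,b}$. For $i=N+1$ every tuple has $|\mathbf k|<i$, and branching once more gives the empty line.

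We have used $s^{O(d)}$ lines, each of size $s^{O(d)}$. The total size is $2^{O(dN^{1/d}\log N)}$.
\end{proof}

\subsection{Perfect matchings and Tseitin formulas}

\begin{proof}[Proof of Corollary \ref{cor:pm}]
We use the following result of Biswas and Nenadov \cite[Section 5]{BN}. For suitable constants $\Delta_0,\varepsilon,\alpha$, let $G$ be as in the corollary. Let $J$ have maximum degree at most $5$ and an odd number of vertices, at most $\alpha N/\log N$. Then $G$ contains a subdivision of $J$ in which all paths have odd length, and the vertices outside it have a perfect matching.

Start from the bipartite graph whose vertices are the pigeons and holes in the clouds of $X_n$, and whose edges are the arcs. Replace each vertex of degree $k$ by a path on $2k-1$ vertices, attaching its $i$th edge to the $(2i-1)$st vertex of the path. The resulting graph $J$ has maximum degree $3$ and an odd number $O(nL^2)$ of vertices. So we may take $n=N/\log^{O(1)}N$.

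Given a flow $Y$, choose the edges of $J$ that belong to $\mu(Y)$. Whenever one of them is attached to a path, match the rest of that path in the unique way. The choices at a vertex of $J$ depend on the flow at a single cloud, and they cover the vertex exactly once if that cloud is balanced.

Now pass to $G$ as in \cite{BN}. Along the path that subdivides an edge of $J$, alternate the value of that edge with its negation. Choose the perfect matching outside the subdivision, and no other edges. At each vertex of $G$ we get the constraint of a vertex of $J$, or a constraint that always holds and depends on at most one edge of $J$. Hence $\PM(G)$ is local over $X_n$, and Theorem \ref{thm:local} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tseitin}]
By Chekuri and Chuzhoy \cite{CC}, the graph $G$ contains a subdivision of a graph $H$ with $O(k^4)$ vertices and treewidth $k'\ge k/\log^{O(1)}k$. By \cite{GM} (see \cite[Lemma 4.1]{HKPS}), $H$ has a set $W$ of at least $k'/3$ vertices and a unit flow between each ordered pair in $W$, with total flow $O(k'\log k')$ through any vertex. So a random path between a uniform pair in $W$ contains a given vertex with probability $O(\log k'/k')$.

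Put $n=\lfloor k'/\log^2k'\rfloor$. Place the vertices of $X_n$ independently and uniformly in $W$, and route each edge $e$ along such a random path $P_e$. If a vertex of $H$ lies on $31s$ paths, then $s$ of the corresponding edges form a matching. This has probability at most $O(n\log k'/k')^s\le2^{-s}$. Take $s=\lceil5\log k\rceil$. By a union bound, we can arrange that every vertex of $H$, and hence every vertex of $G$, lies on $O(\log k)$ paths.

As $G$ is connected, some assignment $r$ satisfies every parity constraint except the one at the position of $o$. Map a flow $Y$ to $r+\sum_eY_eP_e$ modulo $2$. For a clause $\gamma$ at a vertex $u$ of $G$, let $S_\gamma$ consist of the endpoints of the edges whose paths contain $u$. This set has size $O(\log k)\le\ell^2$, and the flow on $E(S_\gamma)$ determines the variables at $u$. It contains all vertices placed at $u$, so the constraint at $u$ holds when $Y$ is balanced on $S_\gamma$. The formula is therefore local over $X_n$, and Theorem \ref{thm:local} applies.
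\end{proof}

\section{Related Work And Concluding Remarks}\label{sec:related}

Pitassi, Rossman, Servedio and Tan \cite{PRST} already proved a switching lemma for Tseitin formulas by embedding one expander in another. They obtained superpolynomial bounds up to depth $o(\sqrt{\log N})$. The later bounds of H\aa stad \cite{HTse,HPHP} and of H\aa stad and Risse \cite{HR} embed a grid in a grid, and are polynomial in the side length in the exponent. A grid with $N$ vertices has separators of size $O(\sqrt N)$, which is why we return to expanders. Galesi, Itsykson, Riazanov and Sofronova \cite{GIRS} used grid minors to prove bounds of the form $2^{k^{\Omega(1/d)}}$ for Tseitin formulas of treewidth $k$. Austrin and Risse \cite{AR} obtained $2^{N^{\Omega(1/d)}}$ for perfect matchings in random regular graphs, and Biswas and Nenadov \cite{BN} note that their embedding extends such bounds to spectral expanders. Our two corollaries replace the unspecified constants in these exponents by $1$.

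Several ingredients are borrowed. Evaluations come from \cite{KPW,UF}, and the union argument in Lemma \ref{lem:extend} follows the width lower bounds of Ben-Sasson and Wigderson \cite{BW}. Encoding a long branch of a canonical tree is Razborov's method \cite{Raz}. We phrase it as a union bound over certificates, in the manner of Kelley \cite{Kel}. Our clouds play a role similar to the mini-squares of \cite{HPHP}, and routing along random paths of a concurrent flow appears in \cite{GM}. The upper bound uses the counting idea of Buss \cite{Buss} with a block representation like the one sketched for parities in \cite{HR}. The new parts are the masked embedding and the test in Step 3 of Lemma \ref{lem:switch}. That test finds the next term while the paths to be predicted remain hidden, so each round costs only one factor of $t$.

A polylogarithmic gap remains in the exponent of Theorem \ref{thm:main}, and our constant $C$ is very large. We therefore claim no improvement over \cite{HPHP} when $d$ is of order $\log N/\log\log N$, or over \cite{HR} for Tseitin formulas on the grid itself. Some of the loss is built into the method, since the paths have logarithmic length. We leave open whether the true size for fixed $d$ is $2^{\Theta(N^{1/d})}$.

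\end{document}
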